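\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{Exam}[Thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bun}{Bun}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\be}{\mathbf e}
\newcommand{\sH}{\mathsf H}
\newcommand{\g}{\mathfrak g}

\title{Level-rank dualities on curves for all rational dual pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

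\begin{document}
\maketitle

\begin{abstract}
Level-rank duality has a local form, which is a branching rule, and a global form, which compares conformal blocks on a curve. The global form has so far been studied one family at a time. In this paper we prove it for every pair of mutual commutants $A,B$ in a vertex operator algebra $V$, all three strongly rational, in every genus and for arbitrary modules. Restriction identifies the coinvariants of $B$ with those linear maps from the conformal blocks of $V$ to the conformal blocks of $A$ that commute with an explicit finite dimensional algebra. The proof doubles the curve and needs no dimension formula. As applications, we obtain strange duality for all such pairs in holomorphic vertex operator algebras, and we express the conformal blocks of discrete series $W$-algebras and of parafermions by theta functions. We also show that the conformal blocks of any simple Lie algebra are generated by those of level one.
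\end{abstract}

\tableofcontents

\section{Introduction}

When two algebras are each other's commutant in a third, one expects the representations of either to be governed by those of the other. For affine Lie algebras this principle is called level-rank duality. Its local form is the decomposition of a Fock space under two commuting affine algebras. This decomposition was found by Frenkel \cite{Fr} in type $A^{(1)}$ and by Hasegawa \cite{Has} in the other untwisted classical types. Hu, Huang, Li and Qi \cite{HHLQ} recently proved it for all classical affine types by one argument, based on the Virasoro algebra.

The global form, also called strange duality, concerns conformal blocks on a curve. A branching rule induces a map between spaces of conformal blocks, and the problem is to determine its kernel and image. In type $A$ this was solved by Nakanishi and Tsuchiya \cite{NT} in genus zero, and by Belkale \cite{Be1,Be2} and Marian and Oprea \cite{MO} in all genera. There are further theorems for symplectic groups \cite{Abe,Be2}, for level one pairs in $E_8$ \cite{BP,Mu2}, and for odd orthogonal algebras in genus zero \cite{Mu1}. Each depends on the combinatorics of its own family. Mukhopadhyay and Wentworth \cite{MW} found examples in which the two sides of the obvious map have different dimensions, and remarked that no statement for other dual pairs had been formulated.

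In this paper we give such a statement and prove it. Let $(A,B)$ be a \emph{dual pair} in a vertex operator algebra $V$. By this we mean that $A$ and $B$ are each other's commutant in $V$, that their conformal vectors add up to that of $V$, and that $A,B,V$ are strongly rational. Let $C$ be a connected smooth projective complex curve with marked points $p_1,\dots,p_n$, $n\geq1$, and write $\cV_U(C;-)$ for the conformal blocks of $U=A,B,V$. Take $A$-modules $X_i$ and $V$-modules $W_i$, and form the $B$-modules
\[
M_i=\Hom_A(X_i,W_i).
\]
Composition with an element of $M_1\otimes\dots\otimes M_n$ turns a conformal block of $V$ into one of $A$.

These maps have some obvious symmetries. Consider the simple $A$-modules $e$ for which $e\otimes B$ occurs in a simple $V$-module $\hat e$. They span a braided fusion category $\cE$, which embeds in the module categories of both $A$ and $V$. Put $\be=\bigoplus e$ and $\hat\be=\bigoplus\hat e$, and attach these modules to one more point of $C$. Creating, moving and fusing points labelled by $\cE$ defines a finite dimensional algebra $R$, which acts on the conformal blocks of both $A$ and $V$ (Definition \ref{def-R}). Our main theorem says that commuting with $R$ is the only constraint.

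\begin{Thm}\label{main}
For every dual pair, every marked curve $C$ and all modules $X_i,W_i$, restriction of conformal blocks induces an isomorphism
\[
\Theta:\ \cV_B(C;\vec M)^*\ \xrightarrow{\ \sim\ }\
\Hom_R\bigl(\cV_V(C;\vec W,\hat\be),\ \cV_A(C;\vec X,\be)\bigr).
\]
In particular, if $\cE$ is trivial, then $\cV_B(C;\vec M)^*\cong\Hom_{\mathbb C}\bigl(\cV_V(C;\vec W),\cV_A(C;\vec X)\bigr)$.
\end{Thm}

In the usual examples the modules $e$ form a finite abelian group $Z$, and $R$-linearity means invariance under $H_1(C\setminus\{p_i\},Z)$; see Corollary \ref{pointed}. If $V$ is holomorphic, that is, if $V$ is its only simple module, we get a perfect pairing.

\begin{Cor}\label{strange}
Let $(A,B)$ be a dual pair in a holomorphic $V$, and put $X^\vee=\Hom_A(X,V)$. The conformal block of $V$, which is unique up to a scalar, induces an isomorphism
\[
\cV_B(C;X_1^\vee,\dots,X_n^\vee)^*\cong\cV_A(C;X_1,\dots,X_n).
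\]
\end{Cor}

The theorem also gives a geometric meaning to the conformal blocks of some non-affine algebras. Let $G$ be a simply connected simple group with Lie algebra $\g$, centre $Z$ and coroot lattice $Q^\vee$. For $k\geq1$ put $\sH_k=H^0(\Bun_G(C),\cL^k)$, where $\cL$ is the positive generator of the Picard group. Let $\sH_k^T$ be the abelian counterpart, namely the space of conformal blocks of the lattice vertex algebra of $\sqrt k\,Q^\vee$. We write $\cV_U(C)$ when the only label is the vacuum module.

\begin{Cor}\label{theta}
{\rm(1)} Suppose $G$ is simply laced, and let $\mathcal W$ be the simple principal $W$-algebra of $\g$ at level $-h^\vee+\frac{k+h^\vee}{k+h^\vee+1}$. Then restriction induces an isomorphism
\[
\cV_{\mathcal W}(C)^*\otimes\sH_1\cong\Hom_{\mathbb C}(\sH_k,\sH_{k+1}).
\]
For $G=SL_2$ these algebras form the unitary discrete series of the Virasoro algebra.

{\rm(2)} For any $G$, the parafermion algebra $K=K(\g,k)$ satisfies
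$\cV_K(C)^*\cong\Hom_{\mathbb C}(\sH_k,\sH_k^T)^{H_1(C,Z)}$.
\end{Cor}

Part of the method works with no finiteness assumption on the commutant.

\begin{Thm}\label{generation}
Let $A\subset V$ be strongly rational, with $\omega_V-\omega_A$ in the commutant of $A$. Suppose that all eigenvalues of $L_0^V-L_0^A$ on $V/A$ are positive. Then $\cV_A(C;\vec X)$ is spanned by the blocks $\phi\circ(m_1\otimes\dots\otimes m_n)$, where the $W_i$ run over the $V$-modules, $\phi\in\cV_V(C;\vec W)$ and $m_i\in\Hom_A(X_i,W_i)$.

In particular, for every simple Lie algebra, every conformal block of level $k$ is a sum of restrictions of products of $k$ conformal blocks of level one.
\end{Thm}

A formula like that of Theorem \ref{main} was predicted for gauged WZW models by Moore and Seiberg \cite{MS}, Witten \cite{Wi} and Hori \cite{Ho}. The closest mathematical results concern module categories. Fr\"ohlich, Fuchs, Runkel and Schweigert \cite{FFRS} described the category of a coset, and \cite{CKM2} constructs braid-reversing equivalences from commuting pairs. Such results can give an abstract isomorphism between two spaces of conformal blocks. The content of strange duality, and of Theorem \ref{main}, is that the natural map is an isomorphism.

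The compatibility of this map with connections and sewing was exploited in \cite{NT,Be2,BP,Pa} to reduce to explicit computations on $\mathbb P^1$. We use it differently. We sew $C$ to its complex conjugate and obtain a surface that bounds a handlebody. Along the meridians of this handlebody, the map can be computed from the commutant property alone. Comparing the answer with the decomposition along the seams gives the theorem. This idea is borrowed from the doubling method for theta lifts \cite{Ra}, and the last step is the averaging argument in Higman's criterion for separability.

Section 2 collects the facts on conformal blocks that we use, and Section 3 constructs $\cE$. Section 4 describes the graphical model and the algebra $R$. The two theorems are proved in Section 5 and the corollaries in Section 6. Section 7 returns to the classical pairs.

\section{Preliminaries for conformal blocks}

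In this section we set up notation and state the known results on which the proofs rest.

\subsection{Conformal blocks and sewing}

A vertex operator algebra $U$ is \emph{strongly rational} if it is simple, of CFT type, self-dual, $C_2$-cofinite and rational. Its modules of finite length form a modular tensor category $\cC_U$ \cite{Hu}. We write $\boxtimes$ for the tensor product, $\mathcal Y$ for its canonical intertwining operator, $X'$ for the contragredient of $X$, and $\Irr U$ for the finite set of simple modules. All conformal weights are rational.

Marked points always carry local coordinates. A \emph{conformal block} in $\cV_U(C;X_1,\dots,X_n)$ is a linear form on $X_1\otimes\dots\otimes X_n$ which is invariant under the fields of $U$ that are regular outside the marked points \cite{FBZ}. The dual space is the space of coinvariants. For a disconnected curve one takes the tensor product over the components. The following facts are proved in \cite{TUY} for affine algebras and in \cite{DGT1,DGT2,Gui} in general; see also \cite{Gui2}.

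\begin{itemize}
\item[(B1)] Spaces of conformal blocks are finite dimensional. Evaluation on the vacuum vector shows that adding a point labelled by $U$ does not change them, and we add such points whenever needed. Also $\cV_U(\mathbb P^1;X,Y')\cong\Hom_U(X,Y)$, with $\id_X$ corresponding to the canonical pairing.

\item[(B2)] In families of curves, conformal blocks form vector bundles with a projectively flat connection. Along a vector field $\partial$ it is given by
\[
\phi\longmapsto\partial\phi+\phi\circ\sum_{i,k}a_{ik}L_k^{(i)},
\]
up to a scalar term independent of the modules. Here $L_k^{(i)}$ acts at the $i$-th point, and the functions $a_{ik}$ do not depend on $U$. If the curve is fixed and only some points and their coordinates move, then only the $L_k$ with $k\geq-1$ at these points occur, and the connection is flat.

\item[(B3)] Let $C$ be obtained from $\tilde C$ by sewing two marked points through the equation $zz'=q$. For a module $Y$ with dual homogeneous bases $y_a,y^a$ of $Y,Y'$, put
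\[
(S_Y\psi)(v)=\sum_a\psi(v\otimes q^{L_0}y_a\otimes y^a).
\]
This series converges on a punctured disc independent of $\psi$ and $v$. The maps $S_Y$ are compatible with parallel transport in $q$ and in $\tilde C$, up to a scalar independent of the modules, and they give an isomorphism
\[
\bigoplus_{Y\in\Irr U}\cV_U(\tilde C;\vec X,Y,Y')\xrightarrow{\ \sim\ }\cV_U(C;\vec X).
\]
When several pairs of points are sewn we write $S_{\vec Y}$.
\end{itemize}

These structures form a modular functor; see \cite[Chapters 6 and 7]{BK} and \cite{DW}. Three-point blocks on $\mathbb P^1$ are intertwining operators, and their sewings are products and iterates, so the genus zero part of this functor is $\cC_U$. We may therefore speak of the conformal blocks of a topological surface, and decompose them along any system of disjoint circles. We always use the same complex structures and paths for $A$, $B$ and $V$. The symbol $\doteq$ means equality up to a nonzero scalar.

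\subsection{Restriction}

Let $(A,B)$ be a dual pair in $V$. Every $V$-module decomposes over $A\otimes B$ as
\begin{equation}\label{branch}
W=\bigoplus_{Y\in\Irr A}Y\otimes\Hom_A(Y,W)=\bigoplus_{N\in\Irr B}\Hom_B(N,W)\otimes N.
\end{equation}
Put $W^B=\Hom_B(B,W)$. Evaluation at the vacuum identifies $W^B$ with the subspace of $W$ killed by all $L_k^B$, $k\geq-1$. The commutant property says that
\begin{equation}\label{commutant}
V^B=A,\qquad \Hom_A(A,V)=B.
\end{equation}

Since $L^V_k=L^A_k$ on $A$ for $k\geq-1$, a conformal block of $V$ is invariant under the fields of $A$. The same holds for $B$. Hence any $A\otimes B$-module maps $X_i\otimes N_i\to W_i$ induce a map
\[
\res:\cV_V(C;\vec W)\longrightarrow\cV_A(C;\vec X)\otimes\cV_B(C;\vec N).
\]

\begin{Lem}\label{res}
The map $\res$ commutes with parallel transport, up to a scalar independent of the modules. Moreover, if we restrict at the sewn points by means of \eqref{branch} and its dual, then
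\begin{align}
\res\circ\, S_W&=\sum_{Y\in\Irr A}\bigl(S_Y\otimes S_{\Hom_A(Y,W)}\bigr)\circ\res,\label{sewA}\\
\res\circ\, S_W&=\sum_{N\in\Irr B}\bigl(S_{\Hom_B(N,W)}\otimes S_N\bigr)\circ\res.\label{sewB}
\end{align}
\end{Lem}

\begin{proof}
We have $L_k^V=L_k^A+L_k^B$, so the first claim follows from (B2). For the second, use in (B3) a basis of $W$ adapted to \eqref{branch}, and write $q^{L_0^V}=q^{L_0^A}\otimes q^{L_0^B}$.
\end{proof}

\section{The common subcategory}

In this section we determine the simple $V$-modules $W$ with $W^B\neq0$. They correspond to what physicists call field identifications. The argument is a standard use of induction; compare \cite{FFRS,CKM2}.

We recall the following from \cite{KO,HKL,CKM1}. The algebra $V$ is a commutative algebra in $\cC_{A\otimes B}$, which is the Deligne product of $\cC_A$ and $\cC_B$. Its local modules form the ribbon category $\cC_V$. The tensor product over $V$ is a quotient of that over $A\otimes B$, and its canonical intertwining operator is the induced one. The induction functor $Y\mapsto V\boxtimes Y$ is a tensor functor, left adjoint to restriction. The module $V\boxtimes Y$ is local if and only if $Y$ has trivial double braiding with $V$, and induction is braided on such objects.

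The invariant form of $V$ is nondegenerate, so $V$ is a Frobenius algebra in $\cC_{A\otimes B}$. Thus induction is also right adjoint to restriction.

For $X\in\cC_A$ put $\hat X=V\boxtimes(X\otimes B)$. Let $\cE$ be the full subcategory of those $X$ for which $\hat X$ is local. It is the centralizer in $\cC_A$ of the $A$-modules occurring in $V$, so it is a ribbon fusion subcategory.

\begin{Prop}\label{E}
\begin{enumerate}
\item[\rm(1)] The functor $e\mapsto\hat e$ is a fully faithful ribbon functor $\cE\to\cC_V$, and $\hat e^B=e$.
\item[\rm(2)] The canonical intertwining operator of $\hat e_1\boxtimes\hat e_2\cong\widehat{e_1\boxtimes e_2}$ restricts to that of $e_1\boxtimes e_2$.
\item[\rm(3)] A simple $V$-module $W$ has $W^B\neq0$ if and only if $W\cong\hat e$ for a simple $e\in\cE$.
\end{enumerate}
\end{Prop}

\begin{proof}
For any $X\in\cC_A$ we have $\hat X=\bigoplus_N(\Hom_B(N,V)\boxtimes X)\otimes N$ over $A\otimes B$. By \eqref{commutant}, $\hat X^B=X$. Adjunction gives $\Hom_V(\hat X,\hat Y)=\Hom_A(X,Y)$. Twists are preserved because $L_0^V=L_0^A$ on $e\subset\hat e$. This proves (1). Statement (2) follows from the description of the tensor product over $V$ recalled above.

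For (3), let $W$ be simple and let $X\subset W^B$ be a simple submodule. Adjunction gives a surjection $\hat X\to W$ which is injective on $X\otimes B$. Its kernel $K$ satisfies $K^B=0$, since $\hat X^B=X$. By the second adjunction,
\[
\Hom_V(K,\hat X)=\Hom_{A\otimes B}(K,X\otimes B)=0.
\]
So $K=0$. Hence $\hat X\cong W$ is local and $X\in\cE$. The converse is contained in (1).
\end{proof}

From now on we regard $\cE$ as a subcategory of both $\cC_A$ and $\cC_V$.

\section{Graphical configurations: ribbon graphs and Verlinde operators}

In this section we describe conformal blocks by ribbon graphs and define the algebra $R$. Conformal blocks are contravariant in the modules, so coupons are labelled by morphisms of the opposite category. This is again a ribbon fusion category, and we suppress the distinction.

\subsection{Handlebodies and doubles}

Let $\cC$ be a ribbon fusion category, and let $H$ be a handlebody with labelled framed points on its boundary. The \emph{skein space} $\Sk_\cC(H)$ is spanned by the $\cC$-coloured ribbon graphs in $H$ ending at these points, modulo the relations that hold in $\cC$ inside a ball. Suppose that disjoint discs $\Delta_1,\dots,\Delta_r$ cut $H$ into balls. Fusing the strands that cross each disc gives the usual decomposition
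\begin{equation}\label{discs}
\Sk_\cC(H)=\bigoplus_{Y_1,\dots,Y_r\ \mathrm{simple}}\ \bigotimes_{\mathrm{balls}}\Sk_\cC(\mathrm{ball}),
\end{equation}
where a single strand of colour $Y_j$ crosses $\Delta_j$. The summand in which every $Y_j$ is the unit object is the \emph{vacuum summand}.

Let $S$ be obtained from a connected curve $C$ by removing small discs around a nonempty set of marked points, with labels $\vec Y$. A $\cC_U$-coloured graph $\Gamma$ in $S\times[0,1]$ defines a \emph{Verlinde operator} $\rho_{\vec Y}(\Gamma)$. It maps the conformal blocks with the additional points of $\Gamma$ at height $0$ to those with the points at height $1$. It is composed of the following elementary moves:
\begin{itemize}
\item[(a)] moving the additional points on the fixed curve, by parallel transport;
\item[(b)] applying a module homomorphism at one point;
\item[(c)] inserting or deleting a point labelled by $U$;
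\item[(d)] splitting a point labelled by $N_1\boxtimes N_2$ into two nearby points, by the isomorphism that sends $\phi$ to $\phi(\,\cdots\otimes\mathcal Y(n_1,z)n_2)$, or applying the inverse isomorphism.
\end{itemize}

A modular functor is determined by its genus zero part \cite[Chapter 5]{BK}, \cite{AU}. Thus the functor of Section 2 is that of the Reshetikhin--Turaev field theory of $\cC_U$; see also \cite{DW}. We use two standard properties of this theory \cite[Chapters IV and V]{Tu}, \cite[Chapter 4]{BK}.

\begin{itemize}
\item[(T1)] There is an isomorphism $\Sk_{\cC_U}(H)\cong\cV_U(\partial H)$. For every system of discs as above, it agrees on the summand $\vec Y$ of \eqref{discs} with $S_{\vec Y}$, up to a nonzero scalar independent of the labels on $\partial H$.

\item[(T2)] The conformal blocks of the conjugate curve $\bar C$, with contragredient labels, are dual to those of $C$. Let $H=S\times[0,1]$, so that $\partial H$ is obtained by sewing $C$ to $\bar C$ along the \emph{seams} $\partial S$. Decompose $\cV_U(\partial H)$ along the seams. Then the component of a graph $\Gamma$ with seam labels $\vec Y$ is $\kappa_{\vec Y}\rho_{\vec Y}(\Gamma)$, for a nonzero constant $\kappa_{\vec Y}$ independent of $\Gamma$.
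\end{itemize}
In (T2), taking a component amounts to attaching $2$-handles along the seams, with cocores coloured by $\vec Y$. This turns $H$ into the cylinder $C\times[0,1]$.

\subsection{The algebra $R$}\label{sec-R}

Let $C$ have genus $g$, and let $S$ be the complement of discs around all of $p_1,\dots,p_n$. Present $S$ as a disc with $r=2g+n-1$ bands, and choose a point $x$ in the disc. Recall that $\be$ is the sum of the simple objects of $\cE$, each taken once.

\begin{Def}\label{def-R}
For $\cC=\cE,\cC_A,\cC_V$, let $R,R_A,R_V$ respectively be the skein space $\Sk_\cC(S\times[0,1])$, with one strand of colour $\be$ entering at $(x,0)$ and one leaving at $(x,1)$. The product is given by stacking.
\end{Def}

The cocores of the bands, multiplied by $[0,1]$, are $r$ discs that cut $S\times[0,1]$ into one ball. By \eqref{discs} and Proposition \ref{E}(1), $R$ is a finite dimensional subalgebra of both $R_A$ and $R_V$. It is the sum of the summands whose colours lie in $\cE$. Let
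\[
\mathsf E:R_V\longrightarrow R
\]
be the projection that kills the other summands.

\begin{Lem}\label{average}
There are a linear form $\tau$ on $R_V$ and finitely many elements $u_i,u^i\in R$ with the following properties.
\begin{enumerate}
\item[\rm(1)] The bilinear form $(y,y')\mapsto\tau(yy')$ on $R_V$ is nondegenerate.
\item[\rm(2)] $\mathsf E(y)=\sum_i\tau(u_iy)\,u^i$ for all $y\in R_V$.
\item[\rm(3)] $\sum_iu^iu_i$ is a nonzero multiple of $1$.
\end{enumerate}
\end{Lem}

\begin{proof}
The vacuum summand of $R_V$ is $\End(\be)=\bigoplus_e\mathbb C\,\id_e$. Put $\tau(\id_e)=1$, and let $\tau$ vanish on the other summands.

For simple colours $\vec Y=(Y_1,\dots,Y_r)$ put $d_{\vec Y}=\prod_j\dim Y_j$, which is nonzero. Let $c_{\vec Y}$ be the graph consisting of one cup of colour $Y_j$ along the core of the $j$-th band, for each $j$. Its $2r$ ends lie in the disc, and we write $T_{\vec Y}$ for the tensor product of their labels. Let $c^{\vec Y}$ be the mirror image, consisting of caps. The graph $c^{\vec Y}c_{\vec Y}$ has one unknot in each band, so
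\begin{equation}\label{loops}
c^{\vec Y}c_{\vec Y}=d_{\vec Y}.
\end{equation}
In $c_{\vec Y}c^{\vec N}$, two antiparallel strands of colours $Y_j$ and $N_j$ cross the $j$-th disc. The unit object occurs in $Y_j\boxtimes N_j'$ only if $Y_j=N_j$. In that case the projection onto it is $(\dim Y_j)^{-1}$ times a cap and a cup, and inserting these turns the two arcs into two vertical strands. Therefore the vacuum component of $c_{\vec Y}c^{\vec N}$ is $\delta_{\vec Y,\vec N}\,d_{\vec Y}^{-1}\,\id_{T_{\vec Y}}$.

For coupons $f:\be\boxtimes T_{\vec Y}\to\be$ and $h:\be\to\be\boxtimes T_{\vec N}$, placed in the disc, put
\[
u_f=f\circ(\id_\be\boxtimes c_{\vec Y}),\qquad u^h=d_{\vec N}\,(\id_\be\boxtimes c^{\vec N})\circ h.
\]
By \eqref{discs}, each of these two families parametrizes $R_V$, and it parametrizes $R$ when the colours are restricted to $\cE$. The computation above gives
\begin{equation}\label{pairing}
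\tau(u_fu^h)=\delta_{\vec Y,\vec N}\,\tau(f\circ h).
\end{equation}
For $\vec Y=\vec N$ the right side is a perfect pairing, by semisimplicity. This proves (1).

Now let $\vec Y$ lie in $\cE$. Every simple summand of $\be\boxtimes T_{\vec Y}$ occurs exactly once in $\be$. A decomposition of $\be\boxtimes T_{\vec Y}$ into simple objects therefore gives bases $f_a,h_a$ of the two coupon spaces with
\[
\tau(f_ah_b)=\delta_{ab},\qquad\sum_ah_af_a=\id.
\]
For $i=(\vec Y,a)$ put $u_i=u_{f_a}$ and $u^i=u^{h_a}$. Then (2) follows from \eqref{pairing}, by testing on $y=u^h$. By \eqref{loops},
\[
\sum_iu^iu_i=\sum_{\vec Y}d_{\vec Y}\,\id_\be\boxtimes(c^{\vec Y}c_{\vec Y})=\Bigl(\sum_e(\dim e)^2\Bigr)^r\cdot1.
\]
The sum in parentheses is the global dimension of $\cE$, which is nonzero \cite[Theorem 2.3]{ENO}.
\end{proof}

\subsection{The duality map}

Let $M_i=\Hom_A(X_i,W_i)$ and $m\in M_1\otimes\dots\otimes M_n$. For additional points with labels $e_1,\dots,e_s\in\cE$, define
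\[
\theta_m:\cV_V(C;\vec W,\hat e_1,\dots,\hat e_s)\longrightarrow\cV_A(C;\vec X,e_1,\dots,e_s)
\]
by composing a block with $m$ and with the inclusions $e_j\subset\hat e_j$. Equivalently, we apply $\res$ with the $B$-label $B$ at the additional points, and evaluate the factor belonging to $B$ on $m$ and on vacuum vectors. By (B1), $\theta_m$ depends only on the class $b$ of $m$ in $\cV_B(C;\vec M)^*$. We write $\theta_b=(\id\otimes b)\circ\res$.

\begin{Lem}\label{equivariant}
The maps $\theta_b$ commute with the Verlinde operators of all $\cE$-coloured graphs.
\end{Lem}

\begin{proof}
We check the elementary moves. On $e=\hat e^B$ we have $L_k^V=L_k^A$ for $k\geq-1$, so (a) follows from the last sentence of (B2). Move (b) follows from the naturality of the inclusion $e\subset\hat e$. Move (c) holds because $A$ and $V=\hat A$ have the same vacuum vector. Move (d) is Proposition \ref{E}(2).
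\end{proof}

Taking the single additional point $x$ with label $\be$, we obtain the map $\Theta:b\mapsto\theta_b$ of Theorem \ref{main}.

\section{Level-rank duality}

We now prove Theorems \ref{main} and \ref{generation}. Both are additive in the modules, so we assume that all $X_i$ and $W_i$ are simple. In each of the three arguments below we compute on the boundary of a handlebody twice, once along discs and once along seams.

\subsection{Injectivity}

Let $S_0$ be the complement in $C$ of a disc around $x$, and put $H_0=S_0\times[0,1]$. The points $p_i$ stay marked on both copies of $S_0$. Let $\Gamma_{\vec W}\in\cV_V(\partial H_0)$ be the graph consisting of the vertical strands $p_i\times[0,1]$ with colours $W_i$. Define $\Gamma_{\vec X}\in\cV_A(\partial H_0)$ and $\Gamma_{\vec M}\in\cV_B(\partial H_0)$ in the same way. We restrict by means of the dual inclusions $X_i\otimes M_i\subset W_i$ and $X_i'\otimes M_i'\subset W_i'$.

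Choose $2g+n$ disjoint arcs that cut $S_0$ into one unmarked disc and $n$ discs, each containing one $p_i$. Their products with $[0,1]$ cut $H_0$ into an empty ball and $n$ balls with one strand each. Since the $X_i$ are simple, the vacuum summand of $\cV_A(\partial H_0)$ is the line spanned by $\Gamma_{\vec X}$. Let $\alpha$ be the linear form that equals $1$ on $\Gamma_{\vec X}$ and vanishes on the other summands.

By (T1), $\Gamma_{\vec W}\doteq S_{V,\dots,V}(\psi)$, where $\psi$ is the product of the canonical pairings of the $W_i$. Apply \eqref{sewA} at every disc. The form $\alpha$ selects the term $Y=A$, and $\Hom_A(A,V)=B$. The canonical pairing of $W_i$ restricts to the product of those of $X_i$ and $M_i$. Hence
\begin{equation}\label{double1}
(\alpha\otimes\id)\res\Gamma_{\vec W}\doteq\Gamma_{\vec M}.
\end{equation}

Next decompose along the seam $\partial S_0$. Write $\Gamma_{\vec W}=\sum_{W\in\Irr V}S_W\psi_W$, with
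\[
\psi_W\in\cV_V(C;\vec W,W)\otimes\cV_V(\bar C;\vec W',W').
\]
Take the component of \eqref{double1} with seam label $B$. By (T2), on the right we get a nonzero multiple of the identity tensor in $\cV_B(C;\vec M)\otimes\cV_B(C;\vec M)^*$. By \eqref{sewB} and Proposition \ref{E}(3), on the left we get
\begin{equation}\label{double2}
\sum_{e\in\Irr\cE}\bigl((\alpha\circ S_e)\otimes\id\bigr)\res\psi_{\hat e}.
\end{equation}

Suppose that $\Theta(b)=0$. Then $(\id\otimes b)\res\phi=0$ for all simple $e\in\cE$ and all $\phi\in\cV_V(C;\vec W,\hat e)$. So contracting the first tensor factor of \eqref{double2} with $b$ gives zero. Contracting the identity tensor with $b$ gives $b$. Therefore $b=0$, and $\Theta$ is injective.

\subsection{Surjectivity}

Let $H=S\times[0,1]$ be as in \S\ref{sec-R}. For simple labels put
\[
P_{\vec X}=\cV_A(C;\vec X,\be),\qquad Q_{\vec W}=\cV_V(C;\vec W,\hat\be).
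\]
By (T1), (T2) and (B3), the Verlinde operators give algebra isomorphisms
\begin{equation}\label{blocks}
R_A=\cV_A(\partial H;\be,\be')\cong\bigoplus_{\vec X}\End P_{\vec X},\qquad
R_V=\cV_V(\partial H;\hat\be,\hat\be')\cong\bigoplus_{\vec W}\End Q_{\vec W}.
\end{equation}
The vacuum summand of $\cV_B(\partial H;B,B)$ is spanned by the empty graph. Let $\beta$ be the linear form that equals $1$ on the empty graph and vanishes on the other summands of \eqref{discs}. Using $\be=\hat\be^B$ and $\be'=(\hat\be')^B$, define
\[
\vartheta=(\id\otimes\beta)\circ\res:\ R_V\longrightarrow R_A.
\]

\begin{Lem}\label{seams}
Let $P=P_{\vec X}$ and $Q=Q_{\vec W}$. There are finitely many maps $t_j:Q\to P$ in the image of $\Theta$, and linear maps $s_j:P\to Q$, such that
\[
\vartheta(y)|_P=\sum_jt_j\,y\,s_j\qquad\text{for all }y\in\End Q\subset R_V.
\]
\end{Lem}

\begin{proof}
By (T2), $\End Q$ is spanned by the elements $S_{\vec W}(\phi\otimes\bar\phi)$, where $\phi\in Q$ and $\bar\phi\in\cV_V(\bar C;\vec W',\hat\be')=Q^*$. The composite $\beta\circ S_{\vec M}$ is a linear form on $\cV_B(C;\vec M)\otimes\cV_B(\bar C;\vec M')$. Write it as $\sum_jb_j\otimes\bar b_j$. By \eqref{sewA}, the component of $\vartheta(S_{\vec W}(\phi\otimes\bar\phi))$ with seam labels $\vec X$ is
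\[
\sum_j\theta_{b_j}(\phi)\otimes\theta_{\bar b_j}(\bar\phi)\in P\otimes P^*.
\]
Take $t_j=\theta_{b_j}$. Take for $s_j$ the transpose of $\theta_{\bar b_j}:Q^*\to P^*$, rescaled to absorb the constants in (T2).
\end{proof}

\begin{Lem}\label{expectation}
We have $\vartheta=c\,\mathsf E$ for a nonzero constant $c$.
\end{Lem}

\begin{proof}
Apply \eqref{sewB} at the $r$ discs. The form $\beta$ selects the term $N=B$ at each of them. So $\vartheta$ maps the summand of $R_V$ with colours $Y_1,\dots,Y_r$ into the image of $S_{Y_1^B,\dots,Y_r^B}$. By Proposition \ref{E}(3), it vanishes on that summand unless all the colours lie in $\cE$. Thus $\vartheta$ vanishes on $\ker\mathsf E$.

The unit of $R_V$ is the vertical strand at $x$. Up to a scalar it is $S_{V,\dots,V}$ applied to the canonical pairing of $\hat\be$. This pairing restricts to that of $\be$, and $V^B=A$. Hence $\vartheta(1)=c\cdot1$ with $c\neq0$.

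The maps $t_j$ in Lemma \ref{seams} are $R$-linear by Lemma \ref{equivariant}. Using Lemma \ref{seams} for all $\vec X$ and $\vec W$, together with \eqref{blocks}, we get $\vartheta(uy)=u\,\vartheta(y)$ for $u\in R$ and $y\in R_V$. Taking $y=1$ gives $\vartheta(u)=cu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only surjectivity remains. Fix $P=P_{\vec X}$ and $Q=Q_{\vec W}$. On the factor $\End Q$ of $R_V$ we have $\tau(y)=\tr(wy)$ for some $w\in\End Q$. By Lemma \ref{average}(1), $w$ is invertible. Lemmas \ref{average}(2), \ref{seams} and \ref{expectation} give
\[
\sum_jt_j\,y\,s_j=c\sum_i\tr(wu_iy)\,u^i|_P\qquad(y\in\End Q).
\]
Take $y=v\otimes\xi$ with $v\in Q$ and $\xi\in Q^*$, and evaluate at $p\in P$. We obtain
\[
\sum_j\xi(s_jp)\,t_j(v)=c\sum_i\xi(wu_iv)\,u^ip.
\]
Let $f:Q\to P$ be the map $v\mapsto\xi(wv)p$. The last equation says that
\[
c\sum_iu^ifu_i=\sum_j\xi(s_jp)\,t_j,
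\]
which lies in the image of $\Theta$. Since $w$ is invertible, such maps $f$ span $\Hom_{\mathbb C}(Q,P)$. Hence $\sum_iu^ifu_i$ lies in the image of $\Theta$ for every linear map $f:Q\to P$.

If $f$ is $R$-linear, then $\sum_iu^ifu_i=(\sum_iu^iu_i)f$. By Lemma \ref{average}(3) this is a nonzero multiple of $f$. So $f$ lies in the image of $\Theta$.
\end{proof}

\subsection{Arbitrary commutants}

When the commutant is not assumed rational, the form $\beta$ is not available. We replace it by a limit.

\begin{proof}[Proof of Theorem \ref{generation}]
Put $L_k^\perp=L_k^V-L_k^A$. Every $V$-module is a direct sum of simple $A$-modules, so the first equality in \eqref{branch} still holds. The $L_k^\perp$ act on $\Hom_A(Y,W)$. The eigenspaces of $L_0^\perp$ are finite dimensional, and its eigenvalues are bounded below. For any marked curve, let $\cU\subset\cV_A$ be the span of all restrictions $\phi\circ m$.

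\emph{Step 1: $\cU$ is preserved by parallel transport.} Consider a family over a disc. By (B2), the covariant derivative of $\phi\circ m$ is $(\nabla\phi)\circ m$ plus a finite combination, with holomorphic coefficients, of $\phi\circ m$ and of the sections $\phi\circ L_k^{\perp(i)}m$. So in a flat trivialization, all Taylor coefficients of $\phi\circ m$ at a point lie in the space $\cU$ at that point. It follows that $\cU$ is constant.

\emph{Step 2: sewing.} Sew several pairs of points with the same parameter $q$. As in Lemma \ref{res}, we have an identity of formal Puiseux series
\begin{equation}\label{series}
(S_{\vec W}\psi)\circ m=\sum_{\vec Y}S_{\vec Y}\Bigl(\sum_sq^s\psi_{\vec Y,s}\Bigr),\qquad
\psi_{\vec Y,s}=\sum_a\psi\circ(m\otimes n_a\otimes n^a).
\end{equation}
Here $n_a$ runs over a basis of the $s$-eigenspace of $L_0^\perp$ in $\bigotimes_j\Hom_A(Y_j,W_j)$, and $n^a$ is the dual basis in $\bigotimes_j\Hom_A(Y_j',W_j')$. By (B3), evaluation on suitable finitely many vectors turns $\bigoplus S_{\vec Y}$ into an invertible matrix of convergent Puiseux series. By Cramer's rule, the inner series in \eqref{series} converge on a punctured disc independent of $\psi$ and $m$.

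\emph{Step 3: doubling.} Let $H=S\times[0,1]$, with one point of $S\times\{0\}$ labelled by $A$. Apply \eqref{series} at the $r$ discs. Take all $W_j=V$, take for $\psi$ the vacuum block of $\mathbb P^1$, and take for $m$ the inclusion $A\subset V$. By hypothesis all exponents $s$ are positive, except for a single term with $s=0$. That term is the vacuum block of $A$. By Step 1 and (B3), $\cU(\partial H)$ is a constant subspace in the trivialization $\bigoplus S_{\vec Y}$. Letting $q\to0$, we see that it contains the empty graph.

Now apply \eqref{series} at the seams. Since every block of $V$ is a sum of sewn blocks, we get
\[
\cU(\partial H)\subset\bigoplus_{\vec X}S_{\vec X}\bigl(\cU(C;\vec X)\otimes\cV_A(\bar C;\vec X')\bigr).
\]
By (T2), the $\vec X$-component of the empty graph is a nonzero multiple of the identity tensor. Hence $\cU(C;\vec X)=\cV_A(C;\vec X)$.

\emph{Step 4: the diagonal embedding.} Let $L_k(\g)$ be the simple affine vertex algebra of level $k$. Take $V=L_1(\g)^{\otimes k}$, and let $A=L_k(\g)$ be the diagonal subalgebra. Consider a highest weight vector for $A$ in $V$, of degree $d>0$ and weight $\nu$. Then $\nu$ is a sum of at most $d$ roots, and $(\nu|\alpha_{\max})\leq k$ for the highest root $\alpha_{\max}$. Writing $\varrho$ for the Weyl vector, we get
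\[
(\nu|\nu+2\varrho)\leq d\,(\alpha_{\max}|\nu+2\varrho)\leq d\,(k+2h^\vee-2)<2d\,(k+h^\vee).
\]
An estimate of this kind is used in \cite[\S5.2]{HHLQ}. On the $A$-module generated by our vector, $L_0^\perp$ acts by $d-(\nu|\nu+2\varrho)/2(k+h^\vee)$, which is therefore positive. So the hypothesis holds. Finally, the conformal blocks of $V$ are spanned by products of $k$ blocks of level one.
\end{proof}

\section{Strange dualities and theta functions}

In this section we make Theorem \ref{main} explicit in the main cases.

\subsection{Holomorphic algebras}

\begin{proof}[Proof of Corollary \ref{strange}]
The category $\cC_V$ has one simple object. So $\cE$ is trivial by Proposition \ref{E}, and $R=\mathbb C$. By (B3) the conformal blocks of $V$ form a line. Now apply Theorem \ref{main}.
\end{proof}

\begin{Exam}
There are holomorphic vertex operator algebras of central charge $24$ which are conformal extensions of
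\[
L_2(E_8)\otimes L_1(B_8)\qquad\text{and}\qquad L_2(E_7)\otimes\bigl(L_1(B_5)\otimes L_1(F_4)\bigr);
\]
see \cite{Sch,MoS}. The conformal weights of the nontrivial simple modules of the four factors are, in order,
\[
\tfrac{15}{16},\tfrac32;\qquad\tfrac{17}{16},\tfrac12;\qquad
\tfrac{57}{80},\tfrac9{10},\tfrac{21}{16},\tfrac75,\tfrac32;\qquad
\tfrac{103}{80},\tfrac{11}{10},\tfrac{11}{16},\tfrac35,\tfrac12.
\]
None is an integer. So no factor has a proper conformal extension of CFT type, and both pairs are dual pairs. Recall that $\cV_{L_k(\g)}(C)=H^0(\Bun_G,\cL^k)$ \cite{KNR,LS}. We obtain, on every curve, strange dualities for exceptional groups at level two:
\begin{align*}
H^0(\Bun_{E_8},\cL^2)^*&\cong H^0(\Bun_{Spin_{17}},\cL),\\
H^0(\Bun_{E_7},\cL^2)^*&\cong H^0(\Bun_{Spin_{11}},\cL)\otimes H^0(\Bun_{F_4},\cL).
\end{align*}
\end{Exam}

\subsection{Simple currents}

\begin{Cor}\label{pointed}
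Suppose that the simple objects of $\cE$ are invertible, and let $Z$ be the group they form. Then
\[
\cV_B(C;\vec M)^*\cong\bigoplus_{z\in Z}\Hom_{\mathbb C}\bigl(\cV_V(C;\vec W,\hat z),\cV_A(C;\vec X,z)\bigr)^{H_1(S,Z)},
\]
where $H_1(S,Z)$ acts by conjugation with Verlinde operators.
\end{Cor}

\begin{proof}
For colours in $\cE$, each $T_{\vec Y}$ in the proof of Lemma \ref{average} is now isomorphic to the unit object. Hence $R=\bigoplus_zR_z$, where $R_z=\id_zR\,\id_z$ has one basis element for each colouring in $Z^r=H_1(S,Z)$. This element can be drawn as the vertical strand $z$ together with a product of loops through the bands. Loops with invertible colours are invertible, and colours add under stacking. So $R_z$ is a twisted group algebra of $H_1(S,Z)$. Its cocycle cancels under conjugation, and the claim follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{theta}]
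We apply Corollary \ref{pointed} with $n=1$, $X_1=A$ and $W_1=V$. Then $M_1=B$ and $H_1(S,Z)=H_1(C,Z)$. We use the following consequence of (B3). If all simple $U$-modules are invertible, then $\dim\cV_U(C)=|\Irr U|^g$, and there are no nonzero blocks with exactly one nontrivial simple label.

(1) By \cite{ACL,Ar}, $A=L_{k+1}(\g)$ and $B=\mathcal W$ form a dual pair in $V=L_k(\g)\otimes L_1(\g)$. By the same papers, the multiplicity space of $L_{k+1}(\lambda)$ in $L_k(\mu)\otimes L_1(\nu)$ is nonzero exactly when $\lambda-\mu-\nu$ is in the root lattice. It is then a simple $\mathcal W$-module, and two such modules are isomorphic exactly when the pairs $(\mu,\lambda)$ lie in one orbit of the centre $Z$. So the simple objects of $\cE$ form the group $Z$. They are given by
\[
z=L((k+1)\Lambda_j),\qquad\hat z=L(k\Lambda_j)\otimes L(\Lambda_j),
\]
where $\Lambda_j$ runs over the fundamental weights of level one.

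All simple $L_1(\g)$-modules are invertible, so only the trivial $z$ contributes. With $F=\Hom_{\mathbb C}(\sH_k,\sH_{k+1})$ we get
\[
\cV_{\mathcal W}(C)^*\cong\Hom_{\mathbb C}(\sH_1,F)^{H_1(C,Z)}.
\]
Here $H_1(C,Z)$ acts projectively on $\sH_1$ and on $F$, with the same cocycle. By (T1) and (T2) for $L_1(\g)$, its operators span $\End\sH_1$. Its order is $|Z|^{2g}=(\dim\sH_1)^2$, so the twisted group algebra is $\End\sH_1$. Thus $F$ is a sum of copies of $\sH_1$, and the evaluation map $\cV_{\mathcal W}(C)^*\otimes\sH_1\to F$ is bijective.

(2) The lattice algebra $A$ of $\sqrt k\,Q^\vee$ and $B=K$ form a dual pair in $V=L_k(\g)$; see \cite{DR} and the references there. By \cite[Proposition 11.4]{Kac}, the lowest eigenvalue of $L_0^B$ on $L_k(\lambda)$ is attained on the highest weight vector. It equals
\[
\frac{(\lambda|\lambda+2\varrho)}{2(k+h^\vee)}-\frac{(\lambda|\lambda)}{2k}.
\]
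By \cite[\S13.11]{Kac} this number is nonnegative, and it vanishes exactly on the $Z$-orbit of the vacuum module. By unitarity, a vector killed by $L_0^B$ lies in $W^B$. So the simple objects of $\cE$ again form the group $Z$. All simple $A$-modules are invertible, so only the trivial $z$ contributes. This gives (2).
\end{proof}

\section{Concluding comments}

We end by relating Theorem \ref{main} to the classical pairs and by stating its limits.

\subsection{The untwisted classical pairs}

For these pairs, $\cE$ is read from the branching rules of \cite{Fr,Has} and \cite[Theorem 1.1]{HHLQ}, by selecting the summands in which the second algebra has its vacuum weight. With the usual normalization of levels, and with $l,r\geq5$ odd in the last row, one finds the following.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c|c|c}
\hline
$V$&$A$&$B$&$Z$&generator $z$&$\hat z$\\
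\hline
$L_1(\mathfrak{sl}_{lr})$&$L_r(\mathfrak{sl}_l)$&$L_l(\mathfrak{sl}_r)$&$\mathbb Z/l$&$L(r\Lambda_1)$&$L(\Lambda_r)$\\
$L_1(\mathfrak{so}_{4lr})$&$L_r(\mathfrak{sp}_{2l})$&$L_l(\mathfrak{sp}_{2r})$&$\mathbb Z/2$&$L(r\Lambda_l)$&half-spin\\
$L_1(\mathfrak{so}_{lr})$&$L_r(\mathfrak{so}_l)$&$L_l(\mathfrak{so}_r)$&$\mathbb Z/2$&$L(r\Lambda_1)$&$L(\Lambda_1)$\\
\hline
\end{tabular}
\end{center}
In each row $Z$ is a group of diagram automorphisms. For the first two rows, Corollary \ref{pointed} is a form of the known strange dualities.

For the third row, take $C=\mathbb P^1$ with exactly two spin labels and with simple $M_i$. Both spaces of blocks of $V$ in Corollary \ref{pointed} are then lines. The loops around the marked points act by the same signs for $A$ and $V$. We get
\[
\cV_B(\mathbb P^1;\vec M)^*\cong\cV_A(\mathbb P^1;\vec X)\oplus\cV_A(\mathbb P^1;\vec X,L(r\Lambda_1)).
\]
The second summand accounts for the failure of the injection in \cite[\S1.5]{MW} to be surjective. In higher genus, Corollary \ref{pointed} for this row is in line with the duality of spin Chern--Simons theories in \cite{ABHS}. It appears to conflict with the degeneracy asserted in \cite[\S1.6]{MW}. Nothing here depends on that assertion, and we do not pursue the comparison.

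\subsection{Twisted pairs and limitations}

Let a finite solvable group $D$ act on $V$, preserving $A$, $B$ and their conformal vectors. The fixed point algebras are strongly rational \cite{CM}. The commutant of a subalgebra is the kernel of its operator $L_{-1}$, so $(A^D,B^D)$ is a dual pair in $V^D$. Twisted modules restrict to ordinary modules of the fixed point algebras. In this form Theorem \ref{main} also applies to twisted branching rules such as those of \cite{HHLQ}.

All our statements concern smooth curves. On a nodal curve, the factors $q^{L_0}$ in Lemma \ref{res} can make the restriction map degenerate. The group actions in Corollaries \ref{theta} and \ref{pointed} are defined by Verlinde operators. We have not compared them with the action of $Z$-torsors on $\Bun_G$.

\begin{thebibliography}{99}
\small
\bibitem{Abe} T. Abe, Strange duality for parabolic symplectic bundles on a pointed projective line, IMRN (2008).
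\bibitem{ABHS} O. Aharony, F. Benini, P.-S. Hsin, N. Seiberg, Chern--Simons-matter dualities with $SO$ and $USp$ gauge groups, JHEP 02 (2017), 072.
\bibitem{AU} J. E. Andersen, K. Ueno, Modular functors are determined by their genus zero data, Quantum Topol. 3 (2012).
\bibitem{Ar} T. Arakawa, Rationality of $W$-algebras: principal nilpotent cases, Ann. of Math. 182 (2015).
\bibitem{ACL} T. Arakawa, T. Creutzig, A. Linshaw, $W$-algebras as coset vertex algebras, Invent. Math. 218 (2019).
\bibitem{BK} B. Bakalov, A. Kirillov Jr., \emph{Lectures on tensor categories and modular functors}, AMS, 2001.
\bibitem{Be1} P. Belkale, The strange duality conjecture for generic curves, J. Amer. Math. Soc. 21 (2008).
\bibitem{Be2} P. Belkale, Strange duality and the Hitchin/WZW connection, J. Differential Geom. 82 (2009).
\bibitem{BP} A. Boysal, C. Pauly, Strange duality for Verlinde spaces of exceptional groups at level one, IMRN (2010).
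\bibitem{CM} S. Carnahan, M. Miyamoto, Regularity of fixed-point vertex operator subalgebras, arXiv:1603.05645.
\bibitem{CKM1} T. Creutzig, S. Kanade, R. McRae, Tensor categories for vertex operator superalgebra extensions, Mem. Amer. Math. Soc. 295 (2024).
\bibitem{CKM2} T. Creutzig, S. Kanade, R. McRae, Gluing vertex algebras, Adv. Math. 396 (2022).
\bibitem{DGT1} C. Damiolini, A. Gibney, N. Tarasca, Conformal blocks from vertex algebras and their connections on $\overline{\mathcal M}_{g,n}$, Geom. Topol. 25 (2021).
\bibitem{DGT2} C. Damiolini, A. Gibney, N. Tarasca, On factorization and vector bundles of conformal blocks from vertex algebras, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem{DW} C. Damiolini, L. Woike, Modular functors from conformal blocks of rational vertex operator algebras, preprint, 2025.
\bibitem{DR} C. Dong, L. Ren, Representations of the parafermion vertex operator algebras, Adv. Math. 315 (2017).
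\bibitem{ENO} P. Etingof, D. Nikshych, V. Ostrik, On fusion categories, Ann. of Math. 162 (2005).
\bibitem{FBZ} E. Frenkel, D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., AMS, 2004.
\bibitem{Fr} I. Frenkel, Representations of affine Lie algebras, Hecke modular forms and Korteweg--de Vries type equations, Lecture Notes in Math. 933, 1982.
\bibitem{FFRS} J. Fr\"ohlich, J. Fuchs, I. Runkel, C. Schweigert, Correspondences of ribbon categories, Adv. Math. 199 (2006).
\bibitem{Gui} B. Gui, Convergence of sewing conformal blocks, Commun. Contemp. Math. 26 (2024).
\bibitem{Gui2} B. Gui, Conformal blocks: vector bundle structures, sewing, and factorization, arXiv:2605.17020.
\bibitem{Has} K. Hasegawa, Spin module versions of Weyl's reciprocity theorem for classical Kac--Moody Lie algebras, Publ. RIMS 25 (1989).
\bibitem{Ho} K. Hori, Global aspects of gauged Wess--Zumino--Witten models, Comm. Math. Phys. 182 (1996).
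\bibitem{HHLQ} W. Hu, F. Huang, Y. Li, X. Qi, Level-rank dualities and moving vectors, arXiv:2604.25340.
\bibitem{Hu} Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, Commun. Contemp. Math. 10 (2008).
\bibitem{HKL} Y.-Z. Huang, A. Kirillov Jr., J. Lepowsky, Braided tensor categories and extensions of vertex operator algebras, Comm. Math. Phys. 337 (2015).
\bibitem{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.
\bibitem{KO} A. Kirillov Jr., V. Ostrik, On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories, Adv. Math. 171 (2002).
\bibitem{KNR} S. Kumar, M. S. Narasimhan, A. Ramanathan, Infinite Grassmannians and moduli spaces of $G$-bundles, Math. Ann. 300 (1994).
\bibitem{LS} Y. Laszlo, C. Sorger, The line bundles on the moduli of parabolic $G$-bundles over curves and their sections, Ann. Sci. \'Ec. Norm. Sup\'er. 30 (1997).
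\b
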